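\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{Thm}{Theorem}
\renewcommand{\theThm}{\Alph{Thm}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{prob}{Problem}
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\IR}{\mathbb R}
\newcommand{\IB}{\mathbb B}
\newcommand{\IE}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Quasiconformality and quasisymmetry in Schatten classes]{Quasiconformality and quasisymmetry of homeomorphisms in Schatten classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Metric quasiconformality; quasisymmetry; semisolidity; free quasiconformality; Schatten class; Riesz transform.}

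\begin{abstract}
We prove that Gehring's theorem on the metric definition of quasiconformality holds in a class of infinite dimensional Banach spaces which includes the Schatten classes $S_p$ for $1<p<\infty$, $p\neq2$. Between domains of these spaces, a homeomorphism with bounded pointwise linear dilatation is locally quasisymmetric and freely quasiconformal, quantitatively. No uniformity of scale is assumed. As applications, we solve V\"ais\"al\"a's local-to-global problem for these spaces, and we show that their quasiconformal mappings are closed under inversion and composition.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec-1}

In the early 1960's, Gehring \cite{Ge1,Ge2} showed that a homeomorphism of $\IR^n$ $(n\ge2)$ which distorts the shape of infinitesimal balls by a bounded amount does the same to all balls. Heinonen and Koskela extended this principle to Carnot groups \cite{HK1} and then to Ahlfors regular Loewner spaces \cite{HK2}. These proofs compare length with volume.

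An infinite dimensional Banach space has no such volume. V\"ais\"al\"a \cite{V1,V5} therefore built his free theory of quasiconformal mappings on a global condition, the distortion inequality of Gehring and Osgood \cite{GO} for the quasihyperbolic metric. Many conditions are now known to be equivalent to free quasiconformality, but they all control the mapping at a definite scale. The purpose of this paper is to show that, in some classical infinite dimensional spaces, the original infinitesimal condition is enough. We first recall the terminology.

Throughout, $X$ and $Y$ are real Banach spaces of dimension at least $2$, and complex spaces are regarded as real ones. We write $|\cdot|$ for norms and $\IB(x,r)$ for open balls. For an open set $G\subsetneq X$, we put $\delta_G(x)=\dist(x,X\setminus G)$. If $G$ is a domain, its quasihyperbolic metric $k_G$ is the length metric with density $1/\delta_G$.

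\begin{defin}
A homeomorphism $f:G\to G'$ between domains is {\it $H$-quasiconformal} if
$$\limsup_{r\to0}\frac{L_f(x,r)}{l_f(x,r)}\le H\quad\mbox{for every }x\in G,$$
where $L_f(x,r)=\sup_{|z-x|\le r}|f(z)-f(x)|$ and $l_f(x,r)=\inf_{|z-x|\ge r}|f(z)-f(x)|$.
\end{defin}

\begin{defin}
Let $\eta$ and $\varphi$ be self-homeomorphisms of $[0,\infty)$.
\begin{enumerate}
\item An embedding $f$ is {\it $\eta$-quasisymmetric} if $|a-x|\le t|b-x|$ implies $|f(a)-f(x)|\le\eta(t)|f(b)-f(x)|$. It is {\it weakly $H$-quasisymmetric} if this holds for $t=1$, with $H$ in place of $\eta(1)$.
\item A homeomorphism $f:G\to G'$ between proper subdomains has one of these properties {\it $q$-locally}, $0<q<1$, if it has it on each ball $\IB(x,q\delta_G(x))$.
\item Such an $f$ is {\it $\varphi$-semisolid} if $k_{G'}(f(x),f(z))\le\varphi(k_G(x,z))$ for all $x,z\in G$. It is {\it freely $\varphi$-quasiconformal} if both $f$ and $f^{-1}$ are $\varphi$-semisolid in every subdomain.
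\end{enumerate}
\end{defin}

The following result goes back to V\"ais\"al\"a \cite[Section 7]{V5}. Huang, Rasila, Wang and Zhou proved it in all complete quasiconvex metric spaces.

\begin{Thm}[{\cite[Theorem 1 and Lemma 4.2]{HRWZ}}]\label{Thm-A}
For a homeomorphism $f:G\to G'$ between domains $G\subsetneq X$ and $G'\subsetneq Y$, the following are quantitatively equivalent: $f$ is $\varphi$-semisolid in every subdomain; $f$ is $q$-locally weakly $H$-quasisymmetric; $f$ is $q'$-locally $\eta$-quasisymmetric.
\end{Thm}

These conditions clearly imply quasiconformality. The converse would be the analogue of Gehring's theorem.

\begin{prob}\label{prob-1}
Is every $H$-quasiconformal homeomorphism freely $\varphi$-quasiconformal, with $\varphi$ independent of the mapping and of the domains?
\end{prob}

A positive answer would also settle the local-to-global problem which V\"ais\"al\"a posed in 1990.

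\begin{prob}[{\cite[Section 7]{V1}}]\label{prob-2}
If a homeomorphism is freely $\varphi$-quasiconformal in some neighborhood of each point, must it be freely quasiconformal, quantitatively?
\end{prob}

The closest earlier results on Problem \ref{prob-2} are due to Li, Vuorinen and Wang \cite{LVW} and to Zhou, Li and Rasila \cite{ZLR}. They require the neighborhood of $x$ to be the maximal ball $\IB(x,\delta_G(x))$. To our knowledge, neither problem has been answered positively in any infinite dimensional space. We do so for the following class. Let $S_p^n$ denote the $n\times n$ matrices with the Schatten $p$-norm.

\begin{defin}\label{def-S}
We say that $X$ is of {\it Schatten type} if
\begin{enumerate}
\item $X$ is isomorphic to a closed real subspace of a complex interpolation space $Z_\theta=[Z,\cH]_\theta$, where $0<\theta<1$, $Z$ is a UMD space and $\cH$ is a Hilbert space; and
\item for some $p\in(1,\infty)\setminus\{2\}$, the spaces $S_p^n$ embed linearly in $X$ with distortion bounded independently of $n$.
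\end{enumerate}
\end{defin}

Let $1<p<\infty$, $p\ne2$, and $1<r<\infty$. The Schatten class $S_p$, the noncommutative $L^p$-space of any $\mathrm{II}_1$ factor, $L^r([0,1];S_p)$ and $S_p\oplus L^r[0,1]$ are all of Schatten type; see \cite{HNVW,PX}. Our main result reads as follows.

\begin{thm}\label{thm-1}
Let $X$ and $Y$ be of Schatten type, and let $f:G\to G'$ be a homeomorphism between domains $G\subsetneq X$ and $G'\subsetneq Y$. The following conditions are equivalent:
\begin{enumerate}
\item $f$ is $H$-quasiconformal;
\item $f$ is $q$-locally weakly $H'$-quasisymmetric;
\item $f$ is $\varphi$-semisolid in every subdomain of $G$;
\item $f$ is freely $\psi$-quasiconformal.
\end{enumerate}
The data in each condition depend only on the data in any other one and on the spaces $X$ and $Y$.
\end{thm}

\begin{rem}
$(i)$ The new implication is the one from (1) to (4), which answers Problem \ref{prob-1} in these spaces. In (1), the radius below which $L_f(x,r)/l_f(x,r)$ is controlled may depend on $x$ in an arbitrary way, and no dilatation bound is assumed for $f^{-1}$.

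$(ii)$ The matrix structure is essential to the proof. We make no claim for Hilbert space, for commutative $L^p$-spaces or for $S_1$.
\end{rem}

For mappings of the whole space we obtain Gehring's theorem in its familiar form.

\begin{thm}\label{thm-2}
Let $X$ and $Y$ be of Schatten type, and let $f$ be an $H$-quasiconformal homeomorphism of $X$ onto a domain $G'\subset Y$. Then $G'=Y$, and $f$ is $\eta$-quasisymmetric with $\eta=\eta_{H,X,Y}$.
\end{thm}

Several other basic facts of the Euclidean theory follow as well.

\begin{thm}\label{thm-3}
For homeomorphisms between proper subdomains of spaces of Schatten type, the following hold.
\begin{enumerate}
\item Problem \ref{prob-2} has a positive answer, with a control function depending only on $\varphi$ and the spaces.
\item Inverses and compositions of quasiconformal mappings are quasiconformal, quantitatively.
\item There is a finite dimensional subspace $F=F(H,X,Y)$ of $X$ such that every $H$-quasiconformal $f:G\to G'$ belongs to $W^{1,2}_{\rm loc}(G\cap(x+V))$ for every $x\in X$ and every finite dimensional subspace $V\supset F$.
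\end{enumerate}
\end{thm}

We briefly describe what replaces volume. A rank one matrix of signs and a Gaussian matrix have very different norms in $S_p^n$. This is the fact behind Pisier's property $(\alpha)$ \cite{Pi1}. We show that, nevertheless, the derivatives of a compactly supported function in these two kinds of directions have almost the same $L^2$-norm. Since a quasiconformal mapping stretches all directions comparably, this forces a Caccioppoli inequality with a {\it small} constant on finite dimensional slices. Averages over the slices then give a quasi-isometric embedding between the hyperbolic cones of Bonk and Schramm \cite{BS}, and a Baire category argument removes an a priori regularity assumption. Linear invariants were used earlier by Naor to restrict quasisymmetric embeddings \cite{Na1}, and he also used dimension-free Riesz transforms to prove metric inequalities \cite{Na2}.

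The analytic estimates are collected in Section \ref{sec-2}, and in Section \ref{sec-3} they are applied to slices. Section \ref{sec-4} treats mappings which are already known to be quasisymmetric near each point. Theorem \ref{thm-1} is proved in Section \ref{sec-5}, and Theorems \ref{thm-2} and \ref{thm-3} in Section \ref{sec-6}.

\section{Auxiliary results}\label{sec-2}

\subsection{Notation and standard facts}
From now on $X$ and $Y$ are of Schatten type. The letters $C$ and $c$ denote positive constants which may change from line to line, and $a\asymp b$ means $cb\le a\le Cb$. In this section they never depend on the matrix size $n$.

We refer to \cite{HNVW} for the following facts. If $Z$ is UMD, then $Z$ is reflexive and the Hilbert transform is bounded on $L^2(\IR;Z)$. Also $Z$ is $K$-convex, that is, the projection $\Pi$ onto the linear functions of a standard Gaussian vector is bounded on $Z$-valued $L^2$, independently of the dimension. The space $Z_\theta$ is again UMD, and $L^2(Z_\theta)=[L^2(Z),L^2(\cH)]_\theta$.

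Let $u$ be a function on a finite dimensional normed space with values in a reflexive space, and put $\Delta_wu=u(\cdot+w)-u$. If $u\in L^2$, then $u\in W^{1,2}$ if and only if $\|\Delta_wu\|_{L^2}=O(|w|)$. A continuous $u\in W^{1,2}_{\rm loc}$ is locally absolutely continuous on almost every line in a given direction $w$, and its classical derivative $\partial_wu$ exists almost everywhere and equals $Du\,w$. We write $|Du|$ for the operator norm. The Poincar\'e and Sobolev inequalities hold as in the scalar case.

Identify the real $n\times n$ matrices with $\IR^N$, $N=n^2$. Let $\gamma$ be a standard Gaussian vector in $\IR^N$, and let $\xi=(\epsilon_a\epsilon'_b)_{a,b\le n}$, where the $\epsilon_a$ and $\epsilon'_b$ are independent random signs. For a frequency $k\in\IR^N$, $|k|$ is the Euclidean norm. Two applications of Khintchine's inequality give
\begin{equation}\label{eq-mom}
\IE\ip k\xi^2=|k|^2\quad\mbox{and}\quad \IE|\ip k\xi|^m\le C_m|k|^m .
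\end{equation}
In $S_p^n$ the matrix $\xi$ has norm $n$. The operator norm of $\gamma$ is $O(\sqrt n)$ in mean square, and its Hilbert--Schmidt norm is concentrated near $n$. So in a copy of $S_p^n$ given by Definition \ref{def-S},
\begin{equation}\label{eq-size}
|\xi|\asymp n\quad\mbox{and}\quad g_n:=(\IE|\gamma|^2)^{1/2}\asymp n^{1/2+1/p},
\end{equation}
and $|\gamma|\asymp g_n$ with probability at least $1/2$. The two sizes differ by a factor comparable to $n^\kappa$, where $\kappa=|1/p-1/2|>0$.

In this section $\|\cdot\|$ is the $L^2$-norm with respect to Lebesgue measure and to the random vectors which occur in the expression.

\subsection{Derivatives in rank one and in Gaussian directions}
We first work with finite sums of functions $\chi\otimes z$, where the Fourier transform of $\chi$ is smooth and compactly supported in $\IR^N\setminus\{0\}$. These are dense in $W^{1,2}$. The next lemma is due to Pisier \cite{Pi2}, and we recall its short proof.

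\begin{lem}\label{lem-2.1}
Let $Z$ be UMD, let $\gamma'$ be a nondegenerate centered Gaussian vector in $\IR^N$, and let $\Lambda$ be the Fourier multiplier with symbol $(\IE\ip k{\gamma'}^2)^{1/2}$. Then $\|\Lambda h\|\asymp\|\partial_{\gamma'}h\|$ for $Z$-valued $h$, with constants depending only on $Z$.
\end{lem}

\begin{proof}
After a linear change of variables, $\gamma'=\gamma$. The directional Hilbert transforms $\mathsf H_\gamma$, with symbols $-i\sgn\ip k\gamma$, are uniformly bounded on $L^2(\IR^N;Z)$. Comparison of symbols gives
$$\partial_\gamma h=-\sqrt{\pi/2}\;\Pi(\mathsf H_\gamma\Lambda h)\quad\mbox{and}\quad \Lambda h=\sqrt{\pi/2}\;\IE(\mathsf H_\gamma\partial_\gamma h),$$
and the lemma follows.
\end{proof}

\begin{lem}\label{lem-2.2}
For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for all $n$ and all $h\in W^{1,2}(\IR^N)$ with values in $X$ or $Y$,
$$C_\varepsilon^{-1}n^{-\varepsilon}\|\partial_\gamma h\|\le\|\partial_\xi h\|\le C_\varepsilon n^{\varepsilon}\|\partial_\gamma h\|.$$
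\end{lem}

\begin{proof}
We may take the target to be $Z_\theta$. Put $M=n^\varepsilon$, and let $\Lambda$ have symbol $|k|$. For a fixed $v\in\IR^N$, let $\Lambda_v$ have symbol $(|k|^2+M^{-2}\ip kv^2)^{1/2}$. It corresponds to $\gamma'=\gamma+\gamma_0v/M$, where $\gamma_0$ is an independent standard normal variable. By Jensen's inequality, both $\|\partial_\gamma h\|$ and $M^{-1}\|\partial_vh\|$ are at most $\|\partial_{\gamma'}h\|$. Hence Lemma \ref{lem-2.1} shows that
$$A_v=\Lambda\Lambda_v^{-1},\qquad B_v=M^{-1}\partial_v\Lambda_v^{-1},\qquad T_v=I-A_v^2$$
are bounded on $L^2(Z)$ and on $L^2(Z_\theta)$, uniformly in $n$ and $v$. So are the coordinate Riesz transforms $R_{ab}=\partial_{ab}\Lambda^{-1}$. Let $R_v=\partial_v\Lambda^{-1}$. Since $(I-T_v)R_v=MA_vB_v$, we have, for every $m$,
\begin{equation}\label{eq-split}
R_\xi=M\sum_{j<m}T_\xi^jA_\xi B_\xi+\sum_{a,b}\xi_{ab}T_\xi^mR_{ab}.
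\end{equation}

The symbol of $T_v$ lies between $0$ and $\ip kv^2/(M|k|)^2$. By \eqref{eq-mom} and Plancherel's theorem, the two operators
$$h\mapsto(T_\xi^mh)_\xi\quad\mbox{and}\quad(h_\xi)_\xi\mapsto\IE\,T_\xi^mh_\xi$$
have norm at most $C_mM^{-2m}$ on $\cH$-valued functions. On $Z$-valued functions their norms are at most $C_m$. By interpolation, they are at most $C_mM^{-2m\theta}$ on $Z_\theta$-valued functions.

Choose $m\ge1/(\varepsilon\theta)$, so that $n^2M^{-2m\theta}\le1$. As $|\xi_{ab}|=1$, \eqref{eq-split} yields
$$\|R_\xi h\|\le C_\varepsilon M\|h\|\quad\mbox{and}\quad\|\IE\,R_\xi h_\xi\|\le C_\varepsilon M\|h_\xi\|.$$
Finally, $\partial_\xi h=R_\xi\Lambda h$, and $\Lambda h=-\IE\,R_\xi\partial_\xi h$ by \eqref{eq-mom}. Together with Lemma \ref{lem-2.1}, this proves both inequalities.
\end{proof}

\subsection{A Caccioppoli inequality with a small constant}

\begin{lem}\label{lem-2.3}
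For every $K\ge1$ there is a subspace $F\subset X$, $3\le\dim F<\infty$, with the following property. Let $V\supset F$ be a finite dimensional subspace of $X$, let $\Omega\subset V$ be open, and let $u\in W^{1,2}_{\rm loc}(\Omega)$ take values in $X$ or $Y$. Suppose that, almost everywhere,
\begin{equation}\label{eq-dist}
|Du|\,|w|\le K|Du\,w|\quad\mbox{for all }w\in V.
\end{equation}
Then for every vector $b$ of the target and every Lipschitz function $\zeta\ge0$ with compact support in $\Omega$,
\begin{equation}\label{eq-cacc}
\big\|\zeta|Du|\big\|\le\tfrac14\big\||u-b|\,|D\zeta|\big\|.
\end{equation}
\end{lem}

\begin{proof}
In a copy of $S_p^{mn}$ in $X$, let $F=E_1\oplus\dots\oplus E_m$ consist of the real block diagonal matrices with $m$ blocks of size $n$. Let $D_j\zeta$ be the restriction of $D\zeta$ to $E_j$, and put
$$h=\zeta(u-b),\qquad I=\big\|\zeta|Du|\big\|,\qquad J_j=\big\||u-b|\,|D_j\zeta|\big\|.$$
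For $w\in E_j$, \eqref{eq-dist} gives
$$|w|(I/K-J_j)\le\|\partial_wh\|\le|w|(I+J_j).$$
Apply Lemma \ref{lem-2.2} with $\varepsilon=\kappa/2$ on almost every translate of $E_j$, and integrate. Use the left inequality above for the longer of the vectors $\xi$, $\gamma$, and the right one for the shorter. By \eqref{eq-size},
$$I/K-J_j\le Cn^{-\kappa/2}(I+J_j).$$
Fix $n$ with $Cn^{-\kappa/2}\le1/(2K)$. Then $I\le4KJ_j$ for every $j$.

The blocks form an $\ell^p$-sum, so $(\sum_j|D_j\zeta|^{p'})^{1/p'}\le C|D\zeta|$, where $p'=p/(p-1)$ and $C$ is independent of $m$. Therefore
$$I^2\le\frac{16K^2}m\sum_jJ_j^2\le CK^2m^{-\min\{1,2/p'\}}\big\||u-b|\,|D\zeta|\big\|^2,$$
and it remains to take $m$ large.
\end{proof}

\subsection{Sobolev regularity of quasisymmetric mappings}

\begin{lem}\label{lem-2.4}
For every $\eta$ there is a finite dimensional subspace $E=E(\eta)\subset X$ with the following property. If $V\supset E$ is a finite dimensional subspace of $X$, then every $\eta$-quasisymmetric embedding $u$ of an open ball of $V$ into $X$ or $Y$ belongs to $W^{1,2}_{\rm loc}$.
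\end{lem}

\begin{proof}
Here the constants may depend on $\eta$. Since balls are connected, we may assume that $\eta(t)=C\max\{t^\alpha,t^{1/\alpha}\}$ with $0<\alpha\le1$, by \cite[Corollary 3.12]{TV}. Let $E$ consist of the real matrices in a copy of $S_p^n$, where $n$ will be large.

Let $\zeta$ be a smooth cutoff function supported in the ball, and put
$$h=\zeta u,\qquad\omega(t)=\sup\{\|\Delta_wh\|:w\in V,\ |w|\le t\}.$$
Then $\omega(\tau t)\le(1+\tau)\omega(t)$ for all $\tau>0$. If $\liminf_{t\to0}\omega(t)/t<\infty$, it follows that $\omega(t)=O(t)$, and so $h\in W^{1,2}$. We therefore assume that $\omega(t)/t\to\infty$ and derive a contradiction.

We have $\|\Delta_wh\|=\|\zeta\Delta_wu\|+O(|w|)$ as $w\to0$. For a fixed $\tau>0$, quasisymmetry thus gives $\omega(\tau|w|)\le\eta(\tau)\|\Delta_wh\|+O(|w|)$. The last term can be absorbed, so
\begin{equation}\label{eq-om}
\omega(\tau|w|)\le2\eta(\tau)\|\Delta_wh\|\le2\eta(\tau)\omega(|w|)\quad\mbox{for all small }w.
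\end{equation}
Below, $s>0$ is chosen after all other parameters, and so small that \eqref{eq-om} applies.

Put $P_sh=\IE\,h(\cdot+s\gamma)$, $\Theta=\omega(sg_n)>0$ and $\varepsilon=\alpha\kappa/3$. We have $\|\Delta_{s\gamma}h\|\le C\Theta$, and Gaussian integration by parts gives $s\partial_\gamma P_sh=\Pi(\Delta_{s\gamma}h)$. Hence
\begin{equation}\label{eq-heat}
\|h-P_sh\|+s\|\partial_\gamma P_sh\|\le C\Theta.
\end{equation}
In particular, for every $w\in E$,
\begin{equation}\label{eq-heat2}
\|\Delta_wh\|\le C\Theta+\|\partial_wP_sh\|.
\end{equation}
Lemma \ref{lem-2.2} applies to $P_sh$ on almost every translate of $E$. We distinguish two cases.

\medskip\noindent{\bf Case 1.} $p>2$.

By \eqref{eq-size}, \eqref{eq-om}--\eqref{eq-heat2} and Lemma \ref{lem-2.2},
$$\omega(sn)\le C\|\Delta_{s\xi}h\|\le Cn^\varepsilon\Theta\le Cn^{\varepsilon-\alpha\kappa}\omega(sn).$$
This is impossible for large $n$.

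\medskip\noindent{\bf Case 2.} $p<2$.

Let $A\ge1$. We apply \eqref{eq-om} and \eqref{eq-heat2} to $w=As\gamma$ on the event where $|\gamma|\asymp g_n$, and get
$$\Theta\le C\eta(C/A)\big(\Theta+As\|\partial_\gamma P_sh\|\big).$$
Fix $A$ large, independently of $n$, so that the first term is absorbed. Then Lemma \ref{lem-2.2} gives
\begin{equation}\label{eq-low}
\Theta\le Cn^\varepsilon s\|\partial_\xi P_sh\|.
\end{equation}

Put $M=n^\varepsilon$. Let $Q_\xi$ be the average of the translations by $t\xi$ over $0\le t\le s/M$, and let $U_\xi=I-Q_\xi$. Then $s\partial_\xi Q_\xi=M\Delta_{s\xi/M}$. With $s'=s/\sqrt2$ we obtain
$$s\partial_\xi P_sh=M\sum_{j<m}U_\xi^jP_s\Delta_{s\xi/M}h+\sum_{a,b}\xi_{ab}U_\xi^mP_{s'}\big(s\partial_{ab}P_{s'}h\big).$$
By \eqref{eq-om}, the first sum, with its factor $M$, has norm at most $2^mM\omega(Csn)\le C_mn^{\varepsilon-\alpha\kappa}\Theta$.

The symbol of $U_\xi^mP_{s'}$ is bounded in modulus by $(s|\ip k\xi|/M)^me^{-s^2|k|^2/4}$. By \eqref{eq-mom} and interpolation, as in Lemma \ref{lem-2.2}, this operator has norm at most $C_mM^{-m\theta}$ into the $L^2$-space of both variables. So the second sum has norm at most $C_mn^2M^{-m\theta}\Theta$, by \eqref{eq-heat} for $s'$. Now \eqref{eq-low} becomes
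$$\Theta\le C_m\big(n^{2\varepsilon-\alpha\kappa}+n^{\varepsilon+2-m\theta\varepsilon}\big)\Theta.$$
Choose $m$ so that the second exponent is negative. This is again impossible for large $n$.
\end{proof}

\section{Mappings of finite dimensional slices}\label{sec-3}

We now fix $H\ge1$ and put $K=H^4$. Let $F_X\subset X$ be the subspace given by Lemma \ref{lem-2.3}, and let $F_Y\subset Y$ be the corresponding subspace for $Y$. From here on, constants depend only on $H$, $X$ and $Y$. In particular, they may depend on $F_X$ and $F_Y$. All statements of this section also hold with $X$ and $Y$ interchanged.

For a mapping $h$ defined near a point $x$ of a normed space, let $\lambda_h(x)$ and $\underline\lambda_h(x)$ be the upper and lower limits, in $[0,\infty]$, of $|h(z)-h(x)|/|z-x|$ as $z\to x$. We call $h$ {\it $K$-balanced} at $x$ if $\lambda_h(x)\le K\underline\lambda_h(x)$. If a continuous $u\in W^{1,2}_{\rm loc}$ is $K$-balanced almost everywhere, then it satisfies \eqref{eq-dist}, and $|Du|\le\lambda_u\le K|Du|$ almost everywhere. This is seen by using a countable dense set of directions.

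\subsection{Harnack type estimates}
Let $B$ be the open unit ball of $F_X$, let $d=\dim F_X$, and normalize Lebesgue measure so that $B$ has measure $1$. Fix a large constant $R_0\ge5$, depending only on $F_X$ and $F_Y$. Let $\cF$ be the class of continuous injections $u\in W^{1,2}_{\rm loc}(R_0B)$, with values in $X$ or $Y$, which are $K$-balanced almost everywhere. Put
$$\mu(u)=\int_Bu\quad\mbox{and}\quad\sigma(u)=\|u-\mu(u)\|_{L^2(B)}>0.$$

\begin{lem}\label{lem-3.1}
There is a constant $\varepsilon_0\in(0,1/2)$ such that every $u\in\cF$ has the following properties.
\begin{enumerate}
\item $\|Du\|_{L^2(2B)}\asymp\|Du\|_{L^2(B)}\asymp\sigma(u)$.
\item For each $\varepsilon>0$, we have $\lambda_u\ge c_\varepsilon\sigma(u)$ on $B$ outside a set of measure at most $\varepsilon$.
\item If $\Sigma\subset B$ has measure at least $1-\varepsilon_0$, then $\sigma_\Sigma(u):=\inf_b\|u-b\|_{L^2(\Sigma)}\asymp\sigma(u)$.
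\end{enumerate}
\end{lem}

\begin{proof}
Let $\psi(t)=(1/t-1/4)^d$ on $[1/2,4]$, and put
$$\ell=-\frac{\psi'}\psi=\frac dt+\frac d{4-t},\qquad\varpi=\ell\psi^2t^{d-1}.$$
Logarithmic differentiation shows that $-\varpi'\ge\ell\varpi$, and $\varpi(4)=0$. If $U$ is absolutely continuous and $U(1/2)=0$, then $\int U^2\ell\varpi\le2\int UU'\varpi$. By the Cauchy--Schwarz inequality,
$$\int_{1/2}^4U^2(\psi')^2t^{d-1}\,dt\le4\int_{1/2}^4(U')^2\psi^2t^{d-1}\,dt.$$
It is important that the constant in this Hardy inequality does not depend on $d$.

Extend $\psi$ continuously by constants, and let $\zeta(v)=\psi(|v|)$. We apply the inequality on almost every ray to $U=\chi|u-b|$, where $\chi$ is a radial cutoff which is $0$ on $\frac12B$ and $1$ outside $B$. This gives
$$\big\||u-b|\,|D\zeta|\big\|_{L^2}\le2\big\|\zeta|Du|\big\|_{L^2}+C\|u-b\|_{L^2(B)}.$$
Inserting this in \eqref{eq-cacc} and absorbing the first term, we get
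\begin{equation}\label{eq-in}
\|Du\|_{L^2(2B)}\le C\sigma(u).
\end{equation}
With the Poincar\'e inequality, this proves (1).

A rescaled version of \eqref{eq-in} holds on every ball $B'\subset\frac15R_0B$. Put $\nu=2d/(d+2)$. By the Sobolev--Poincar\'e inequality,
$$\Big(\frac1{|2B'|}\int_{2B'}|Du|^2\Big)^{1/2}\le C\Big(\frac1{|B'|}\int_{B'}|Du|^\nu\Big)^{1/\nu}.$$
As $R_0$ is large, the weight $|Du|^\nu$ is therefore doubling and satisfies a reverse H\"older inequality on all subcubes of a fixed cube containing $B$. Such a weight is an $A_\infty$-weight on that cube \cite{CF}. Thus the set where it is smaller than $t$ times its mean has measure at most $Ct^c$. This proves (2).

For (3), let $b$ be the mean of $u$ over $\Sigma$. By (1) and the Sobolev--Poincar\'e inequality, $\|u-b\|_{L^{2d/(d-2)}(B)}\le C\sigma(u)$. H\"older's inequality on $B\setminus\Sigma$ now gives
$$\sigma(u)\le\|u-b\|_{L^2(B)}\le\sigma_\Sigma(u)+C\varepsilon_0^{1/d}\sigma(u).$$
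We choose $\varepsilon_0$ small. The inequality $\sigma_\Sigma\le\sigma$ is trivial.
\end{proof}

As in \cite{BS}, we equip $X\times(0,\infty)$ and $Y\times(0,\infty)$ with the metric
$$\rho\big((x,r),(x',r')\big)=\log\frac{(|x-x'|+\max\{r,r'\})^2}{rr'}.$$
A bound for $\rho$ means that $r\asymp r'$ and $|x-x'|\le Cr$.

\begin{lem}\label{lem-3.2}
Let $u_t\in\cF$, $0\le t\le1$, be jointly continuous, and let $\Sigma\subset B$ have measure at least $1-\varepsilon_0$. Suppose that, for almost every $v\in\Sigma$, the path $t\mapsto u_t(v)$ is locally absolutely continuous on $(0,1]$ and
$$|\partial_tu_t(v)|\le A\lambda_{u_t}(v)\quad\mbox{for almost every }t.$$
Then the $\rho$-distance between $(\mu(u_0),\sigma(u_0))$ and $(\mu(u_1),\sigma(u_1))$ is at most $C(A)$.
\end{lem}

\begin{proof}
By Minkowski's inequality and Lemma \ref{lem-3.1} (1) and (3),
$$\|u_{t'}-u_t\|_{L^2(\Sigma)}\le CA\int_t^{t'}\sigma_\Sigma(u_\tau)\,d\tau\quad\mbox{for }0\le t<t'\le1.$$
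The left side is at least $|\sigma_\Sigma(u_{t'})-\sigma_\Sigma(u_t)|$. By Gronwall's inequality, all the numbers $\sigma_\Sigma(u_t)$ are comparable, and hence so are the $\sigma(u_t)$. It follows that $\|u_1-u_0\|_{L^2(\Sigma)}\le C(A)\sigma(u_0)$. The mean of $u_t$ over $\Sigma$ differs from $\mu(u_t)$ by at most $C\sigma(u_t)$, and the lemma follows.
\end{proof}

\subsection{Regular homeomorphisms}

\begin{defin}\label{def-reg}
A homeomorphism $f:G\to G'$ between open subsets of $X$ and $Y$ is {\it $H$-regular} if
\begin{enumerate}
\item each point has a neighborhood in which $f$ is quasisymmetric, with a control function which may depend on the point; and
\item $f$ is $H^2$-balanced at $x$ whenever $|f(z)-f(x)|/|z-x|$ has a limit in $[0,\infty]$ along some path in $G\setminus\{x\}$ tending to $x$.
\end{enumerate}
\end{defin}

The inverse of an $H$-regular homeomorphism is $H$-regular, since its difference quotients are the reciprocals of those of $f$. Every $H$-quasiconformal mapping satisfies (2). Indeed, the path meets all small spheres about $x$, so a limit $a$ along it gives $\lambda_f(x)\le Ha$ and $\underline\lambda_f(x)\ge a/H$.

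\begin{lem}\label{lem-3.3}
Let $f:G\to G'$ be $H$-regular, let $g=f^{-1}$, and let $x\in X$.
\begin{enumerate}
\item If $V\supset F_X$ is finite dimensional, then $f\in W^{1,2}_{\rm loc}(G\cap(x+V))$. At almost every point of this slice, $f$ is $H^2$-balanced and $0<\lambda_f<\infty$.
\item For $y\in Y$, the mapping $h_y(z)=g(f(z)+y)$ belongs to $W^{1,2}_{\rm loc}$ on the part of $x+F_X$ where it is defined. At almost every point $z$ there, $h_y$ is $K$-balanced and
\begin{equation}\label{eq-chain}
K^{-1}\lambda_f(z)\lambda_g(f(z)+y)\le\underline\lambda_{h_y}(z)\le\lambda_{h_y}(z)\le\lambda_f(z)\lambda_g(f(z)+y).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
On any piece of a slice where $f$ is known to be in $W^{1,2}$, it has a directional derivative almost everywhere. At such points $\lambda_f<\infty$ and $f$ is $H^2$-balanced.

Let $z\in G\cap(x+V)$, and let $f$ be $\eta$-quasisymmetric near $z$. By Lemma \ref{lem-2.4}, $f$ is in $W^{1,2}$ near $z$ in $z+V+E(\eta)$. By Fubini's theorem, there are points $z_i\to z$ such that the mappings $f(z_i+\cdot)$ are in $W^{1,2}$ on a fixed ball of $V$. They satisfy \eqref{eq-dist} by the first paragraph. Hence \eqref{eq-cacc} bounds their $W^{1,2}$-norms on a smaller ball, independently of $i$. They converge uniformly there to $f(z+\cdot)$, which is therefore in $W^{1,2}$. Lemma \ref{lem-3.1} (2) shows that $\lambda_f>0$ almost everywhere on each translate of $F_X$. This proves (1).

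The mapping $h_y$ is also quasisymmetric near each point. Suppose that it is in $W^{1,2}$ on a piece of a translate of $F_X$, and fix $0\neq w\in F_X$. At almost every $z$ of this piece, $\partial_wh_y(z)$ exists, and $\partial_wf(z)$ exists and is nonzero by (1). Then the difference quotient of $g$ at $f(z)+y$ has a finite limit along the path $t\mapsto f(z+tw)+y$. So $g$ is $H^2$-balanced at that point, and \eqref{eq-chain} follows. The argument of the second paragraph now applies to $h_y$ and proves (2).
\end{proof}

Note that $\eta$ and $E(\eta)$ were used only qualitatively. They do not enter any constant below.

Put $R=R_0+1$. For an open set $D\subset X$ or $D\subset Y$, let
$$\cA(D)=\{(x,r):r>0,\ \IB(x,Rr)\subset D\}.$$
We say that $(x',r')$ is {\it adjacent} to $(x,r)$ if $|x'-x|\le r$ and $r/2\le r'\le2r$. If $f$ is $H$-regular and $(x,r)\in\cA(G)$, then $u(v)=f(x+rv)$ belongs to $\cF$, and we define
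$$\hat f(x,r)=\big(\mu(x,r),\sigma(x,r)\big):=(\mu(u),\sigma(u)).$$
The mapping $\hat g$ is defined in the same way, with $F_Y$ in place of $F_X$.

\begin{lem}\label{lem-3.4}
If $a,a'\in\cA(G)$ and $a'$ is adjacent to $a$, then $\rho(\hat f(a),\hat f(a'))\le C$.
\end{lem}

\begin{proof}
Write $a=(x,r)$ and $a'=(x',r')$, and let $u_t(v)=f(x+t(x'-x)+rv)$. By Lemma \ref{lem-3.3} (1) for $V=F_X+\IR(x'-x)$, the path $t\mapsto u_t(v)$ is absolutely continuous for almost every $v\in B$. Its speed is at most $r\lambda_f$, and $r\lambda_f\le K\lambda_{u_t}$ almost everywhere. So Lemma \ref{lem-3.2} bounds the distance between $\hat f(x,r)$ and $\hat f(x',r)$. The change of radius is controlled by Lemma \ref{lem-3.1} (1), applied with the smaller radius, and the Poincar\'e inequality on $2B$.
\end{proof}

\section{Local quasisymmetry of regular homeomorphisms}\label{sec-4}

This section is devoted to the following lemma.

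\begin{lem}\label{lem-4.1}
Let $f:G\to G'$ be $H$-regular, and let $g=f^{-1}$. There are $q\in(0,1)$ and $\eta$, depending only on $H$, $X$ and $Y$, such that $g$ is $\eta$-quasisymmetric on $\IB(y_0,qr)$ whenever $\IB(y_0,r)\subset G'$. The same holds for $f$ and balls in $G$.
\end{lem}

Since regularity is symmetric in $f$ and $g$, it is enough to treat $g$. Assume that $\IB(y_0,3RS)\subset G'$, and put
$$D'=\IB(y_0,S),\qquad D=g(D'),\qquad x_0=g(y_0),\qquad\cA=\cA(D).$$
Then $\hat f$ maps $\cA$ into $\mathcal C=D'\times(0,2S]$, and $\mathcal C\subset\cA(G')$. Any two points $b,b'\in\mathcal C$ can be joined in $\mathcal C$ by at most $C\rho(b,b')+C$ adjacent steps, going up, across and down. Hence Lemma \ref{lem-3.4}, applied to $g$, gives
\begin{equation}\label{eq-lip}
\rho(\hat g(b),\hat g(b'))\le C\rho(b,b')+C\quad\mbox{for }b,b'\in\mathcal C.
\end{equation}

\subsection{Comparison of the two averages}
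The image of a slice of $X$ need not be close to a slice of $Y$. We connect the two by conjugating translations.

\begin{claim}\label{cla-4.1}
$\rho(\hat g(\hat f(a)),a)\le C$ for every $a\in\cA$.
\end{claim}

\begin{proof}
Write $a=(x,r)$ and $\hat f(a)=(\mu,\sigma)$. Let $B_Y$ be the unit ball of $F_Y$, with normalized measure. For $y\in B_Y$ and $0\le t\le1$, put
$$u_{t,y}(v)=g\big(f(x+rv)+t\sigma y\big).$$
By Lemma \ref{lem-3.3}, each $u_{t,y}$ belongs to $\cF$, and for almost every $v$,
\begin{equation}\label{eq-prod}
\lambda_{u_{t,y}}(v)\asymp r\,\lambda_f(x+rv)\,\lambda_g\big(f(x+rv)+t\sigma y\big).
\end{equation}
By Lemma \ref{lem-3.1} (2), we have $\lambda_f(x+rv)\ge c\sigma/r$ on a set $\Sigma\subset B$ of measure at least $1-\varepsilon_0$.

For each $v$, the mapping $g$ is in $W^{1,2}_{\rm loc}$ on the slice $f(x+rv)+F_Y$. So it is locally absolutely continuous on almost every open ray issuing from $f(x+rv)$. By Fubini's theorem, for almost every $y$ the path $t\mapsto u_{t,y}(v)$ is locally absolutely continuous on $(0,1]$ for almost every $v$. Its speed is at most $\sigma\lambda_g$, and for $v\in\Sigma$ this is at most $C\lambda_{u_{t,y}}(v)$ by \eqref{eq-prod}.

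Thus Lemma \ref{lem-3.2} applies. Since $u_{0,y}(v)=x+rv$, we obtain, for almost every $y$,
$$\|u_{1,y}-x\|_{L^2(B)}\le Cr\quad\mbox{and}\quad\sigma(u_{1,y})\ge cr.$$
By Lemma \ref{lem-3.1} (2), $\lambda_{u_{1,y}}\ge cr$ outside a subset of $B$ of measure at most $1/10$.

By Fubini's theorem, Chebyshev's inequality and Lemma \ref{lem-3.1} (1), each of the following conditions holds for a set of $v\in B$ of measure at least $4/5$:
\begin{enumerate}
\item[(a)] $|f(x+rv)-\mu|\le C\sigma$;
\item[(b)] $\lambda_f(x+rv)\le C\sigma/r$;
\item[(c)] $\int_{B_Y}|u_{1,y}(v)-x|^2\,dy\le Cr^2$;
\item[(d)] for a set of $y\in B_Y$ of measure at least $1/2$, $\lambda_{u_{1,y}}(v)\ge cr$ and \eqref{eq-prod} holds with $t=1$.
\end{enumerate}
Choose $v$ satisfying all four, and put $z=f(x+rv)$ and $\tilde u(y)=g(z+\sigma y)$. By (c), $|\mu(\tilde u)-x|+\sigma(\tilde u)\le Cr$. By (b) and (d), $\sigma\lambda_g(z+\sigma y)\ge cr$ on half of $B_Y$. Since $g$ is balanced almost everywhere on this slice, Lemma \ref{lem-3.1} (1) gives $\sigma(\tilde u)\ge cr$. Therefore $\rho(\hat g(z,\sigma),a)\le C$, and the claim follows from (a) and \eqref{eq-lip}.
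\end{proof}

Claim \ref{cla-4.1} and \eqref{eq-lip} imply that
\begin{equation}\label{eq-qi}
\rho(a,a')\le C\rho(\hat f(a),\hat f(a'))+C\quad\mbox{for all }a,a'\in\cA.
\end{equation}

\subsection{From averages to pointwise estimates}
A {\it chain} is a finite or infinite sequence $a_j=(z_j,r_j)$ in $\cA$ in which each term is adjacent to the preceding one and $r_j=\beta^jr_0$. Here $\beta\ne1$ is a constant, and only three values of it will occur. The chain $(x,2^{-j}r)$, $j\geq0$, is called {\it vertical}. Along it, $\mu\to f(x)$ and $\sigma\to0$ by continuity.

\begin{claim}\label{cla-4.2}
For every chain, $\sum_j\sigma(a_j)+\sum_j|\mu(a_{j+1})-\mu(a_j)|\le C\sup_j\sigma(a_j)$.
\end{claim}

\begin{proof}
Let $M=\sup_j\sigma(a_j)\le2S$, and choose $k$ with $\sigma(a_k)\ge M/2$. By Lemma \ref{lem-3.4}, $|\mu(a_j)-\mu(a_k)|\le C|j-k|M$. Since $\rho(a_j,a_k)\ge|j-k|\,|\log\beta|$, \eqref{eq-qi} gives
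$$|j-k|\le C\log\frac{(1+|j-k|)^2M}{\sigma(a_j)}+C.$$
Hence $\sigma(a_j)\le Ce^{-c|j-k|}M$. We sum over $j$ and use Lemma \ref{lem-3.4} again.
\end{proof}

\begin{claim}\label{cla-4.3}
$|f(x)-\mu(x,r)|\le C\sigma(x,r)$ for every $(x,r)\in\cA$.
\end{claim}

\begin{proof}
By Lemma \ref{lem-3.4} we may assume that $(x,2r)\in\cA$. Put $s_j=\sigma(x,2^{-j}r)$ and $M=\max_js_j$. By Claim \ref{cla-4.2}, it suffices to show that $M\le Cs_0$.

Let $T=\sup_{\IB(x,r)}|f-\mu(x,r)|$, so that $M\le T$. The set $f(\IB(x,r))$ is open and bounded, and its closure lies in $G'$. So its boundary lies in the image of the sphere, and there is $x'$ with $|x'-x|=r$ and $|f(x')-\mu(x,r)|\ge T/2$. Put $s'_j=\sigma(x',2^{-j}r)$ and $M'=\max_js'_j$. By Claim \ref{cla-4.2} and Lemma \ref{lem-3.4}, $T\le CM'$. Hence $\tau:=\min\{M,M'\}\ge cM$.

Let $j$ and $j'$ be the first indices with $s_j\ge\tau$ and $s'_{j'}\ge\tau$. If one of them is $0$, then $\tau\le Cs_0$. Otherwise $s_j\asymp s'_{j'}\asymp\tau$, and the two corresponding means differ by at most $C(j+j')\tau$. Then \eqref{eq-qi} gives
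$$(j+j')\log2\le C\log(j+j')+C.$$
So $j\le C$, and again $\tau\le s_j\le Cs_0$.
\end{proof}

\begin{claim}\label{cla-4.4}
If $(x,2r)\in\cA$ and $|a-x|\le|b-x|=r$, then
$$|f(a)-f(x)|\le C\sigma(x,r)\quad\mbox{and}\quad|f(b)-f(x)|\ge c\,\sigma(x,r).$$
\end{claim}

\begin{proof}
The first inequality follows from Claim \ref{cla-4.3} and Lemma \ref{lem-3.4}. For the second, let $\tau=|f(b)-f(x)|$, and let $j$ and $j'$ be the first indices with $\sigma(x,2^{-j}r)\le\tau$ and $\sigma(b,2^{-j'}r)\le\tau$. If one of them is $0$, we are done. Otherwise both numbers are comparable to $\tau$, and the two corresponding means differ by at most $C\tau$, by Claim \ref{cla-4.3}. Now \eqref{eq-qi} gives $j+j'\le C$, and so $\sigma(x,r)\le C\tau$.
\end{proof}

\subsection{The proof of Lemma \ref{lem-4.1}}
It remains to see that these estimates cover a definite part of $D'$.

\begin{claim}\label{cla-4.5}
We have $D\ne X$, and $\sigma(x_0,\delta/R)\ge cS$, where $\delta=\delta_D(x_0)$.
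\end{claim}

\begin{proof}
Let $a_j=(z_j,r_j)$ be an infinite chain. By Claim \ref{cla-4.2}, $\sigma(a_j)\to0$ and $\mu(a_j)$ converges to a point $y$ of $\overline{D'}\subset G'$. There are $z'_j\in\IB(z_j,r_j)$ with $|f(z'_j)-\mu(a_j)|\le\sigma(a_j)$, and therefore
\begin{equation}\label{eq-end}
z'_j\to g(y).
\end{equation}
In particular, no chain has $|z_j|-r_j\to\infty$.

We use two further kinds of chains. For a unit vector $e$, let $x_t=x_0+te$. The points $(x_t,t/(10R))$, with $t$ in a geometric progression of ratio $1+1/(10R)$, form a chain as long as $\IB(x_t,t/10)\subset D$. We call it {\it ascending}. By the above it cannot be infinite, and so $D\ne X$.

Next let $z\in D$ and $\beta=1-1/(2R)$. Put $z_0=z$ and $r_j=\delta_D(z_j)/R$. Moving from $z_j$ towards an almost nearest point of $X\setminus D$, we find $z_{j+1}$ with $|z_{j+1}-z_j|\le r_j$ and $\delta_D(z_{j+1})=\beta\delta_D(z_j)$. This is a {\it descending} chain from $z$. Its centers stay within $2\delta_D(z)$ of $z$ and converge to a point outside $D$. By \eqref{eq-end}, its means converge to a point of $\partial D'$.

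Let $a_0=(x_0,\delta/R)$, and take a descending chain from $x_0$. By Claims \ref{cla-4.2} and \ref{cla-4.3}, it contains a point $a_*=(z_*,r_*)$ with $\sigma(a_*)\ge cS$. It suffices to prove that $\delta\le Cr_*$, for then $a_*$ is a bounded number of steps from $a_0$.

Choose $e$ pointing from $z_*$ to $x_0$, or arbitrarily if these points coincide. Then $|x_t-z_*|\ge t$ for $t\ge0$. Since ascending chains are finite, there is a first $t_1$ with $\delta_D(x_{t_1})=t_1/10$, and $t_1>\delta/2$. Follow the ascending chain from $t=\delta/2$ for as long as $t\le t_1$, and continue with a descending chain from $x_{t_1}$.

This sequence starts a bounded number of adjacent steps from $a_0$, and its means converge to a point of $\partial D'$. By Claims \ref{cla-4.2} and \ref{cla-4.3}, it too contains a point $a^*=(z^*,r^*)$ with $\sigma(a^*)\ge cS$. By construction, $|z^*-z_*|\ge\delta/4$. On the other hand, $\rho(\hat f(a_*),\hat f(a^*))\le C$, because both means lie in $D'$ and both values of $\sigma$ are comparable to $S$. So \eqref{eq-qi} gives $|z^*-z_*|\le Cr_*$, as required.
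\end{proof}

We can now finish the proof. By Claim \ref{cla-4.4}, $f$ is weakly $C$-quasisymmetric on $\IB(x_0,\delta/(8R))$. Theorem \ref{Thm-A}, applied to this ball, shows that $f$ is $\eta_0$-quasisymmetric on a smaller ball $B_0=\IB(x_0,c_0\delta)$, where $\eta_0$ and $c_0$ depend only on $H$, $X$ and $Y$. By Claims \ref{cla-4.4} and \ref{cla-4.5} and Lemma \ref{lem-3.4}, we have $|f-y_0|\ge c_1S$ on $\partial B_0$. The connected set $g(\IB(y_0,c_1S))$ contains $x_0$ and misses $\partial B_0$, so it lies in $B_0$. The inverse of a quasisymmetric mapping is quasisymmetric, quantitatively, and Lemma \ref{lem-4.1} follows.\qed

\section{The proof of Theorem \ref{thm-1}}\label{sec-5}

Condition (4) contains (3), and (3) implies (2) by Theorem \ref{Thm-A}. Condition (2) implies (1) with $H=H'$, since only points near $x$ matter for $l_f(x,r)$ when $r$ is small. It remains to prove that (1) implies (4).

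Let $f$ be $H$-quasiconformal, and let $U\subset G$ be the open set of points near which $f$ is quasisymmetric. Then $f|_U$ is $H$-regular. By Lemma \ref{lem-4.1} and Theorem \ref{Thm-A}, $f$ is $q$-locally $\eta$-quasisymmetric and freely $\psi$-quasiconformal on each component of $U$, with data depending only on $H$, $X$ and $Y$. So we only have to show that the relatively closed set $A=G\setminus U$ is empty.

Suppose that it is not. Put $H_1=H+1$, and let $A_m$ be the set of all $z\in A$ such that
\begin{equation}\label{eq-baire}
|f(a)-f(z)|\le H_1|f(b)-f(z)|
\end{equation}
whenever $a,b\in G$ and $|a-z|<\min\{|b-z|,1/m\}$. These sets are closed in $A$ and cover $A$. By Baire's theorem, some $A_m$ contains a neighborhood in $A$ of a point $z_0\in A$. By continuity, \eqref{eq-baire} then holds for all $z\in A$ near $z_0$ whenever $|a-z|\le|b-z|$ and $|a-z|<1/m$.

\begin{claim}\label{cla-5.1}
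If $w\in A$ is close to $z_0$ and $r$ is small, then $L_f(w,2r)\le CL_f(w,r)$.
\end{claim}

\begin{proof}
Put $\tau=L_f(w,r)$ and $T=L_f(w,2r)/(H_1(H_1+1))$. We may assume that $T>4\tau$. By \eqref{eq-baire} at $w$,
$$|f(b)-f(w)|\ge(H_1+1)T\quad\mbox{whenever }|b-w|\ge2r.$$
Let $z\in A$ and $r<|z-w|<2r$, and let $b$ be the point at distance $2r$ from $w$ on the ray through $z$. Then $|b-z|\le|w-z|$, and \eqref{eq-baire} at $z$ gives $|f(b)-f(w)|\le(H_1+1)|f(z)-f(w)|$. Hence $|f(z)-f(w)|\ge T$. It follows that the small ring $\{y:\tau<|y-f(w)|<T\}$ misses $f(A)$, and so it lies in $f(U)$.

Fix a unit vector $e$. The segment $[w,w+2re]$ contains a segment $I$ whose image lies in $\{y:2\tau\le|y-f(w)|\le T/2\}$ and joins the two boundary spheres. Let $x\in I$ and $t=|f(x)-f(w)|$. The segment $[w,w-2re]$ contains a point $x'$ with $|f(x')-f(w)|=t$, and $|x-x'|\ge|x-w|>r$.

The points $f(x)$ and $f(x')$ are joined on the sphere $|y-f(w)|=t$ by a plane arc of length at most $4t$, and $\delta_{f(U)}\ge t/2$ on this sphere. So their quasihyperbolic distance in the relevant component of $f(U)$ is at most $8$. The semisolidity of $f^{-1}$ gives
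$$r\le|x-x'|\le e^{\psi(8)}\delta_U(x).$$
Thus $I$ has quasihyperbolic length at most $2e^{\psi(8)}$. Since $f(w)\notin f(U)$, the images of the endpoints of $I$ have quasihyperbolic distance at least $\log(T/(4\tau))$. Hence $\log(T/(4\tau))\le\psi(2e^{\psi(8)})$, which proves the claim.
\end{proof}

\begin{claim}\label{cla-5.2}
$f$ is weakly quasisymmetric in a neighborhood of $z_0$.
\end{claim}

\begin{proof}
Let $x$, $a$, $b$ be close to $z_0$ with $|a-x|\le|b-x|=s$, where $s>0$, and put $\tau=|f(b)-f(x)|$. We must show that $|f(a)-f(x)|\le C\tau$. If $x\in A$, this is \eqref{eq-baire}. If $x\in U$ and $s<q\delta_U(x)$, it follows from the local quasisymmetry on $U$.

In the remaining case we claim that $\delta':=\delta_{f(U)}(f(x))\le C\tau$. Indeed, if $\tau\le\delta'/2$, then $f(x)$ and $f(b)$ have quasihyperbolic distance at most $2\tau/\delta'$. Since $s\ge q\delta_U(x)$, this gives $\log(1+q)\le\psi(2\tau/\delta')$.

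So there is $w\in A$ with $|f(w)-f(x)|\le C\tau$. This point is close to $z_0$, because $f^{-1}$ is continuous. Let $r=\max\{|x-w|,|b-w|\}$. Then $r\ge s/2$, and $L_f(w,r)\le C\tau$ by \eqref{eq-baire}. Since $|a-w|\le3r$, two applications of Claim \ref{cla-5.1} give $|f(a)-f(w)|\le C\tau$, and the claim follows.
\end{proof}

By Claim \ref{cla-5.2} and Theorem \ref{Thm-A}, $f$ is quasisymmetric near $z_0$. This contradicts $z_0\in A$. Hence $U=G$, and Theorem \ref{thm-1} is proved.\qed

\section{The proofs of Theorems \ref{thm-2} and \ref{thm-3}}\label{sec-6}

\subsection{The proof of Theorem \ref{thm-2}}
Apply Theorems \ref{thm-1} and \ref{Thm-A} to the restriction of $f$ to $\IB(0,r)$. They show that $f$ is $\eta$-quasisymmetric on $\IB(0,qr)$, with $q$ and $\eta$ independent of $r$. Letting $r\to\infty$, we see that $f$ is $\eta$-quasisymmetric on $X$. Its inverse is quasisymmetric and hence preserves Cauchy sequences \cite{TV}, so $G'$ is complete. Being both open and closed in $Y$, it equals $Y$.\qed

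\subsection{The proof of Theorem \ref{thm-3}}
If $f$ is freely $\varphi$-quasiconformal near each point, then it is $H(\varphi)$-quasiconformal by Theorem \ref{Thm-A}. So (1) follows from Theorem \ref{thm-1}. By its definition, free quasiconformality is preserved by inversion and composition, and so Theorem \ref{thm-1} also gives (2). Finally, we saw in Section \ref{sec-5} that every $H$-quasiconformal mapping is $H$-regular. Hence (3) holds with $F=F_X$, by Lemma \ref{lem-3.3}.\qed

\end{document}
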